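\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{corollary}{Corollary}
\def\sh#1{\medskip\noindent{\bf #1}\quad}
\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\F{\mathbb F}
\def\cF{\mathcal F}
\def\cB{\mathcal B}
\def\mf{\mathfrak}
\def\Hom{\mathrm{Hom}}
\def\End{\mathrm{End}}

\begin{document}
\title{sl(3) link homology and Conway mutation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that Conway mutation of a knot preserves its reduced rational
sl(3) homology and its unreduced sl(3) homology mod 2. The first result
holds for every sl(N), and implies that mutant knots have the same
HOMFLY-PT homology.
\end{abstract}

\section{Introduction}

Khovanov \cite{Kh} uses webs and foams to assign a complex $\cF(D)$ of
graded abelian groups to a diagram $D$ of an oriented link. His main theorem
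says that Reidemeister moves preserve the homotopy type of $\cF(D)$. The
Euler characteristic of this complex, the quantum $\mf{sl}(3)$ invariant, is
preserved by one more move, Conway mutation. Our aim is to add this move to
Khovanov's theorem.

Suppose that a sphere meets a link $L$ transversely in four points, and let
$T$ be the tangle inside it. The sphere has three rotations of order two that
exchange the points in pairs. With the identity they form a normal subgroup
of the mapping class group, so they do not depend on how we draw $T$. A
\emph{mutation} replaces $T$ by its image under one of these rotations. It is
\emph{positive} if incoming points go to incoming points. Otherwise it is
\emph{negative}, and we also reverse the orientation of all of $T$.

Khovanov and Rozansky \cite{KR1} extended the rational form of Khovanov's
theory to all $\mf{sl}(N)$ by means of matrix factorizations. A marked point
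on $D$ makes their complex $C_N(D)$ a complex of $\Q[x]/(x^N)$-modules. The
\emph{reduced complex} $\overline C_N(D)$ is $C_N(D)/xC_N(D)$, up to a grading
shift. Its homotopy type depends only on the link and the marked component.
Mackaay and Vaz \cite{MV2} identified $C_3(D)$ with $\cF(D)\otimes\Q$,
compatibly with foam maps. Thus $\overline C_3(D)$ is the quotient of
$\cF(D)\otimes\Q$ by the action of a dot at the marked point.

For $N=2$ much is known about mutation. Wehrli \cite{We1} found that a
mutation which exchanges arcs of different components can change the
homology. Invariance mod 2 is due to Bloom \cite{Bl} and Wehrli \cite{We2}.
Kotelskiy, Watson and Zibrowius \cite{KWZ2} recently proved that reduced
homology over any field is invariant under component-preserving mutation.
For $N>2$ the best result we know of is Jaeger's \cite{J}: reduced homology is
invariant under component-preserving mutation if $N$ is odd and the mutation
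is positive. We remove both restrictions.

\begin{theorem}\label{main}
Let $D_1$ and $D_2$ be diagrams of links related by a mutation, positive or
negative, whose four points lie on the marked component. Then
$\overline C_N(D_1)$ and $\overline C_N(D_2)$ are homotopy equivalent for every
$N\ge2$. In particular, mutant knots have isomorphic bigraded reduced rational
$\mf{sl}(3)$ homology.
\end{theorem}

\begin{corollary}\label{homfly}
Mutant knots have isomorphic reduced triply graded HOMFLY-PT homology
\cite{KR2} over $\Q$.
\end{corollary}

Jaeger proved the corollary for positive mutations and conjectured it in
general. Modulo 2 we can treat Khovanov's complex without reducing it.

\begin{theorem}\label{two}
Let $D_1$ and $D_2$ be diagrams of links related by a mutation whose four
points lie on one component. Then $\cF(D_1)\otimes\F_2$ and
$\cF(D_2)\otimes\F_2$ are homotopy equivalent.
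\end{theorem}

Theorem~\ref{two} was announced in \cite{J}, but we know of no written proof.
Ours is short and uses the method of Bar-Natan, Wehrli and Jaeger
\cite{We2,J}. Most of the paper is devoted to Theorem~\ref{main}. We do not
settle whether the unreduced complex of a knot is mutation invariant over $\Q$
or over $\Z$.

Here is the idea of the proof. After a deformation and a change of variables,
the $\mf{sl}(N)$ potential of a four-ended tangle becomes $uvz$, whatever $N$
is. The tangle then gives a complex over a small algebra $\cB$, and mutation
rescales the generators of $\cB$. Indecomposable complexes over $\cB$
correspond to arcs and closed curves on a sphere with four punctures.
Rescaling can only affect closed curves that are non-zero in homology. To
compute reduced homology we may first tensor with the Koszul complex of
$u,v,z$. After this, we show that such a curve makes no loop around any single
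puncture. By a theorem of Beardon, Lehner and Sheingorn \cite{BLS} it is
simple, and the quantum grading rules out simple curves.

This argument owes much to the case $N=2$. The algebra $\cB$, its curves and
the action of mutation by signs are from \cite{KWZ1}. The use of matrix
factorizations to control the fourth puncture is from \cite{KWZ2}, where the
strategy follows Zibrowius's work on link Floer homology \cite{Z}. The
classification of curves in \cite{KWZ2} concerns the cone of $v-u-z$, which is
not homogeneous when $N>2$, and we do not use it. The new steps are the
reduction of every $N$ to $\cB$ in Section~\ref{tangles} and the vanishing of
winding numbers in Proposition~\ref{winding}. For a Fukaya-categorical study
of $\mf{sl}(N)$ complexes of rational tangles see Higgins \cite{Hi}.

We fix $N\ge2$. Extending scalars does not change the dimensions of homology
groups, so we work over $\C$ until Section~\ref{modtwo}.

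\section{Continued fractions and closed geodesics}

A \emph{word} is a sequence $(n_i)_{i\in\Z}$ of non-zero integers, called
letters, together with a colouring of the integers, called vertices, by $I$
and $B$. Both are periodic with an even period $p$. The letter $n_i$ joins the
vertices $i-1$ and $i$, and we require that their colours differ exactly when
both $i$ and $n_i$ are odd. We call $n_i$ a $Y$-letter if $i$ is even and an
$S$-letter if $i$ is odd.

Summing over a period, let $w_z$ and $w_u$ be the sums of the $Y$-letters of
colours $I$ and $B$ respectively, and let $w_v$ be half the sum of the
$S$-letters. These are the \emph{winding numbers}. A word is \emph{balanced}
if
\[ w_u+w_v+(N-1)w_z=0. \]

Write $[a_1,a_2,\dots]=1/(2a_1-1/(2a_2-\cdots))$ and put
\[ r_i=[n_{i+1},n_{i+2},\dots],\qquad l_i=[n_{i-1},n_{i-2},\dots]. \]
The map $x\mapsto1/(2a-x)$ is increasing and takes $[-1,1]$ onto
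$[\frac1{2a+1},\frac1{2a-1}]$. Hence these continued fractions are ordered
lexicographically, letters being compared by their reciprocals. Each has the
sign of its first letter, and changes sign when all letters do. A balanced
word is neither constantly $1$ nor constantly $-1$, so its $r_i$ and $l_i$ lie
in $(-1,1)$.

Let $\phi(x)=x/(1-x)$, and consider three conditions on a word.
\begin{itemize}
\item[(Y)] If $i$ is even then $|n_i|=1$ and $n_i(r_i+l_i)\ge0$.
\item[(S)] If $i$ is odd then $|n_i|\le2$, and $n_i(r_i+l_i)\ge0$ when
$|n_i|=2$.
\item[($\Omega$)] If $i$ is odd and $n_{i-1}=n_i=n_{i+1}=\epsilon=\pm1$, then
$\phi(\epsilon r_{i+1})+\phi(\epsilon l_{i-1})\le0$.
\end{itemize}
We will see that they are incompatible with being balanced. The geometric
input is the following result of \cite{BLS}, for which we include a proof.

\begin{prop}\label{bls}
On a hyperbolic sphere with four cusps, a closed geodesic whose image is not
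a simple closed curve has a simple subloop bounding a disc with one cusp.
\end{prop}

\begin{proof}
By Gauss--Bonnet, a disc with piecewise geodesic boundary and at most two
corners contains a cusp. So does an annulus with piecewise geodesic boundary
whose corners all have angle greater than $\pi$.

Choose a simple subloop $\gamma[0,1]$ with a corner. We may assume that each of
its sides has two cusps. Let $Q$ be the side whose angle exceeds $\pi$. The
geodesic continues into $Q$. Let $t>1$ be the first time at which
$\gamma(t)=\gamma(s)$ for some $0<s<t$. The simple loop $\gamma[s,t]$ bounds a
disc $Q'\subset Q$. If $s\le1$, the rest of $Q$ is a disc with two corners. If
$s>1$, it is an annulus, and both of its angles exceed $\pi$, since
$\gamma[1,s]$ runs inside it from one corner to the other. In either case both
$Q'$ and the rest of $Q$ contain a cusp, so $Q'$ contains exactly one.
\end{proof}

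\begin{prop}\label{noword}
No balanced word satisfies {\rm(Y)}, {\rm(S)} and {\rm($\Omega$)}.
\end{prop}

\begin{proof}
Let $\alpha(\zeta)=\zeta+2$, $\iota(\zeta)=-1/\zeta$ and
$\beta=\iota\alpha\iota$ act on the upper half-plane. The principal congruence
subgroup of level two is free on $\alpha,\beta$. Let $G$ consist of its
elements of even exponent sum in $\beta$. The quotient $\Sigma$ of the
half-plane by $G$ is a sphere with four cusps. The loops around them are
$\alpha$, $\beta\alpha\beta^{-1}$, $\beta^2$ and $(\alpha\beta)^{-2}$, and the
first three form a basis of $H_1(\Sigma)$.

Let $\Delta$ be the region above the unit semicircles centred at the even
integers. Its images under $\langle\alpha,\iota\rangle$ tile the half-plane.
Every parabolic fixed point of $G$ is either the \emph{centre} of a tile (an
image of $\infty$) or an end of a side (an image of $1$).

Suppose that a balanced word satisfies the three conditions. Put
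$g_n(\zeta)=\alpha^n\iota(\zeta)=2n-1/\zeta$, and let $A_i$ be the geodesic
from $l_i$ to $2n_i-r_i$. It enters $\Delta$ through the side centred at $0$
and leaves through the side centred at $2n_i$. We have $A_i=g_{n_i}A_{i+1}$.
Thus $A_i$ is the image of $A_0$ when the $i$-th tile crossed by $A_0$ is moved
to $\Delta$. Moreover $A_0$ is the axis of
\[ g_{n_0}\cdots g_{n_{p-1}}
 =\alpha^{n_0}\beta^{n_1}\cdots\beta^{n_{p-1}}\in G. \]
It covers a closed geodesic $\gamma$ whose coordinates in $H_1(\Sigma)$ are the
three winding numbers.

A simple closed geodesic separates the cusps into two pairs, so up to sign its
class is the sum of two basis vectors. Since our word is balanced, $\gamma$ is
not a multiple of a simple geodesic. By Proposition~\ref{bls}, $A_0$ contains
two points related by a primitive parabolic element $\tau\in G$. Let $\kappa$
be the fixed point of $\tau$. In a coordinate with $\kappa=\infty$, the
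diameter of the semicircle $A_0$ exceeds the length of the translation $\tau$.
There are two cases.

(1) $\kappa$ is the centre of a tile. Move this tile to $\Delta$. Then $\tau$
becomes a translation by $2$ or $4$, so the image of $A_0$ has radius greater
than $1$ and crosses $\Delta$. We may take this image to be some $A_i$. The
translation length is $2$ if $i$ is even and $4$ if $i$ is odd. By (Y) and (S),
the diameter $|2n_i-r_i-l_i|$ is at most this length, a contradiction.

(2) $\kappa$ is an end of a side. Move it to $1$ and use the coordinate
$\eta=1/(1-\zeta)$. Then $g_1$ is $\eta\mapsto\eta-1$, the sides ending at
$\kappa$ are the vertical lines over $\frac12+\Z$, and $\tau$ becomes
$g_1^{\pm4}$. A semicircle of diameter greater than $4$ crosses four of these
lines. So it passes between adjacent sides of three consecutive tiles, and
$n_{i-1}=n_i=n_{i+1}=\pm1$. Reflecting in the imaginary axis if necessary, we
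assume that the sign is $+$. The ends of $A_i$ are at $\eta=2+\phi(l_{i-1})$
and $\eta=-2-\phi(r_{i+1})$, whence
\[ \phi(l_{i-1})+\phi(r_{i+1})>0. \]
For odd $i$ this contradicts ($\Omega$). For even $i$ it shows that one of the
$Y$-letters $n_{i\pm2}$ is positive, hence equal to $1$. We may then replace
$i$ by the odd number $i\pm1$, keeping the same $\kappa$.
\end{proof}

\section{Factorizations of $uvz$}

\subsection{The algebra $\cB$}

Let $R=\C[u,v,z]$, with $\deg u=\deg v=2$ and $\deg z=2N-2$. Denote by $(a;b)$
the matrix factorization $R\oplus R\theta$ of $ab$ with differential
$\partial=a\theta^*+b\theta$. Here $\theta$ is odd, $\theta^2=0$, and
$\theta^*$ is the derivative in $\theta$. We write an even map as a pair
$(f_0,f_1)$. Put
\[ I=(u;vz),\qquad B=(uv;z). \]
Let $S$ denote either of the morphisms $(v,1)\colon I\to B$ and
$(1,v)\colon B\to I$. Let $Y$ denote multiplication by $z$ on $I$ or by $u$ on
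$B$. We grade $I$ and $B$ so that $\deg S=1$.

The closed even maps between these objects are the multiples of $S$ or of the
identity. Writing $[\partial,\cdot]$ for the supercommutator, we have
\begin{equation}\label{table}
\begin{array}{c|ccc}
 & I\to I & I\to B\ \text{ or }\ B\to I & B\to B\\ \hline
{[\partial,\theta]} & u & uS & uv\\
{[\partial,\theta^*]} & vz & zS & z
\end{array}
\end{equation}
The closed odd maps are therefore the multiples of $vz\theta-u\theta^*$,
$z\theta-u\theta^*$ and $z\theta-uv\theta^*$ respectively. Each of these is,
up to sign, the boundary of $(1,0)$ or $(0,1)$. Thus \emph{closed odd maps are
exact}, and in the homotopy category
\[ \End(I)=R/(u,vz),\quad \End(B)=R/(uv,z), \]
while $\Hom(I,B)$ and $\Hom(B,I)$ are free over $R/(u,z)$ on $S$.

So $\cB=\End(I\oplus B)$ is the path algebra on two arrows $S$ and two loops
$Y$, modulo $SY=YS=0$. The central elements $z$ and $u$ are the two loops, and
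$v=S^2$. A \emph{complex over $\cB$} is a bounded complex, over the homotopy
category, of finite sums of grading shifts of $I$ and $B$. An automorphism of
$\cB$ is \emph{diagonal} if it multiplies each of the four generators by a
non-zero scalar. A hat denotes completion at $(u,v,z)$, after which we forget
the quantum grading.

\subsection{Strings and bands}

Given a word, put a copy of $I$ or $B$ at each vertex according to its colour.
Replace each $Y$-letter $n_i$ by an arrow $Y^{|n_i|}$ and each $S$-letter by an
arrow $S^{|n_i|}$. The arrow points from $i-1$ to $i$ if $n_i>0$, and the other
way if $n_i<0$. Suppose that a period has equally many arrows in each
direction. Identify vertices modulo $p$, tensor with a non-zero
finite-dimensional vector space $V$, and multiply one arrow by an invertible
Jordan block on $V$, the \emph{monodromy}. The result is a \emph{band} complex.
A \emph{string} complex is made in the same way from a finite alternating
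sequence of letters, with no identifications and no $V$.

The algebra $\widehat\cB$ is complete and gentle, so the following
classification applies \cite[Theorems 1.1--1.3]{BT}; see also \cite{BD}.
\emph{Every complex over $\widehat\cB$ is isomorphic to a finite sum of
strings, bands and cones of identity maps. The bands in this sum are unique up
to order, and a band determines its monodromy up to conjugation and inversion.}
The result is stated there up to homotopy. It takes this form because homotopy
equivalent complexes without contractible summands are isomorphic.

Suppose that a diagonal automorphism multiplies $u,v,z$ by
$\lambda_u,\lambda_v,\lambda_z$. Rescaling the vertices one at a time, we see
that it preserves each string up to isomorphism, and multiplies the monodromy
of a band by
\begin{equation}\label{monodromy}
\lambda_u^{w_u}\lambda_v^{w_v}\lambda_z^{w_z}.
\end{equation}

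\subsection{An obstruction}

Let $(X,d)$ be a complex over $\cB$ or $\widehat\cB$. Let $d_0$ act on $X^j$ by
$(-1)^j\partial$. We say that $X$ \emph{lifts} if there are module maps
$d_k\colon X^j\to X^{j+k}$ of parity $k-1$, for $k\ge1$, such that $d_1$
represents $d$ and
\begin{equation}\label{lift}
(d_0+d_1+d_2+\cdots)^2=uvz.
\end{equation}

\sh{Example}
Let $M$ be a bounded complex of graded factorizations of $uvz$, possibly of
infinite rank, whose differential $d_M$ squares to zero exactly. Suppose that
each $M^j$ is homotopy equivalent to a finite sum $X^j$ of shifts of $I$ and
$B$. Then the induced complex $X$ lifts. Indeed, $\partial$ vanishes on $X^j$
modulo $(u,v,z)$, so an endomorphism of $X^j$ homotopic to the identity is
invertible. Hence $X^j$ is a deformation retract of $M^j$, with inclusion
$\jmath$, projection $\pi$ and homotopy $H$. The perturbation lemma gives
$d_k=\pm\pi d_M(Hd_M)^{k-1}\jmath$. It applies because adding $d_M$ to $d_0$
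does not change its square, which is central.

\medskip

Let $Z$ be a band all of whose arrows are $Y$, $S$ or $S^2$. Call a directed
path of four consecutive arrows \emph{special} if it reads $Y,S,Y,S^b$ or
$S^b,Y,S,Y$. Let $\omega$ be the sum, over all special paths, of the map
$S^{b-1}$ from the start of the path to its end. Here and below, a map attached
to a path includes the monodromy if the path contains the arrow carrying it.

\begin{prop}\label{obstruction}
If $Z$ is a direct summand of a complex that lifts, then $\omega=dh+hd$ for
some $h$.
\end{prop}

\begin{proof}
We first solve \eqref{lift} on $Z$ through degree three. Let $\delta_1$
represent $d$ by the explicit maps $S$, $S^2=v$ and $Y$ above. To each directed
path of two arrows starting in degree $j$, attach $(-1)^{j+1}\theta$ if its
$Y$-arrow is $u$, and $(-1)^{j+1}\theta^*$ if it is $z$. Let $\delta_2$ be the
sum of these maps. By \eqref{table},
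$d_0\delta_2+\delta_2d_0+\delta_1^2=0$.

A path $S^a,Y,S^b$ contributes two terms to
$\delta_1\delta_2+\delta_2\delta_1$. They are $\pm v\theta$ if $Y=u$ and
$\pm v\theta^*$ if $Y=z$, and they cancel. The terms of a path $Y,S^2,Y$ cancel
too. The paths $z,S,u$ and $u,S,z$, listed in the order of travel, contribute
$(-1)^j(z\theta-u\theta^*)$ and its negative. Attach the even map $(1,0)$ to
each path $z,S,u$ and $(0,1)$ to each path $u,S,z$. Their sum $\delta_3$
satisfies
\[ d_0\delta_3+\delta_3d_0+\delta_1\delta_2+\delta_2\delta_1=0. \]

Now consider $\delta_2^2+\delta_1\delta_3+\delta_3\delta_1$. A path of four
arrows containing $Y,S^2,Y$ contributes $\theta^2=0$ or $\theta^{*2}=0$. A
special path containing $z,S,u$ contributes
$\theta\theta^*+(v^{b-1},0)=(v^{b-1},1)$. One containing $u,S,z$ contributes
$\theta^*\theta+(0,v^{b-1})=(1,v^{b-1})$. In both cases this is $S^{b-1}$, so
the sum represents $\omega$.

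Let $Z\oplus Z'$ be isomorphic to a complex that lifts. A homotopy equivalence
between sums of copies of $\widehat I$ and $\widehat B$ is invertible modulo
$(u,v,z)$, hence invertible. So $Z\oplus Z'$ has a lift $(d_k)$. Conjugation
by $1+g$, where $g$ has homological degree $k$ and parity $k$, adds
$d_0g-gd_0$ to $d_k$ and leaves the earlier terms alone. We may therefore
assume that $d_1$ is block diagonal, with block $\delta_1$ on $Z$. By
\eqref{lift}, the off-diagonal blocks of $d_2$ are then closed and odd, as is
the difference between its $Z$-block and $\delta_2$. They are exact, and a
second conjugation removes them.

In degree three, \eqref{lift} now says that the $Z$-block of $d_3$ is
$\delta_3-h$ with $h$ closed. In degree four it says that
$\omega-\delta_1h-h\delta_1$ is exact, that is, zero over $\widehat\cB$.
\end{proof}

\subsection{Winding numbers}

\begin{prop}\label{winding}
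Let $Z$ be a band with a balanced word. Suppose that $Z$ is a direct summand
of a complex that lifts, and that $u,v,z$ are null-homotopic on $Z$. Then
$w_u=w_v=w_z=0$.
\end{prop}

\begin{proof}
Suppose not. Since the word is balanced,
\begin{equation}\label{nonzero}
(w_u,w_z)\ne(0,0).
\end{equation}
We deduce (Y), (S) and ($\Omega$), contradicting Proposition~\ref{noword}. The
method is to follow a homotopy along two parallel parts of the word, as in the
description of morphisms over gentle algebras in \cite{ALP}.

\sh{Comparing two rays}
Identify the copies of $V$ at all vertices $i\in\Z$ by transport along the
infinite word. For a map $f$ from $Z$ to itself, take its component from $i$ to
$j$, apply $\mathrm{tr}/\dim V$, and forget colours. This gives an element
$f(i,j)$ of $\C[[S,Y]]/(SY)$. Write $f^0(i,j)$ for its constant term, which
vanishes unless $i$ and $j$ have the same colour. If $f=dh+hd$, then
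\begin{equation}\label{unrolled}
f(i,j)=\sum_{k\xrightarrow{c}j}c\,h(i,k)+\sum_{i\xrightarrow{c}k}c\,h(k,j),
\end{equation}
where the sums run over arrows of the infinite word.

For $f=u,v,z$ we have $f(i,j)=0$ unless $i\equiv j\pmod p$. The entry
$\omega(i,j)$ is a sum over special paths from $i$ to vertices $j'\equiv j$.
Each term is a scalar multiple of $S^{b-1}$, and the scalar is $1$ if $j'=j$.
These properties and \eqref{unrolled} are preserved by two symmetries: reading
the word backwards, and reversing all arrows while transposing all matrices.

Suppose that $h^0(x,y)\ne0$, and let $U$ be $S$ or $Y$. Let $x'$ be the vertex
joined to $x$ by a $U$-letter, and let $a$ be the exponent of that arrow, with
sign $+$ if it points away from $x$. Define $y'$ and $b$ likewise from $y$.
Setting the variable other than $U$ to zero in \eqref{unrolled}, we get
\begin{align*}
f(x,y')&=U^b\,h(x,y)+U^a\,h(x',y') &&\text{if } a,b>0,\\
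f(x',y)&=U^{-a}h(x,y)+U^{-b}h(x',y') &&\text{if } a,b<0,\\
f(x,y')&=U^b\,h(x,y) &&\text{if } a<0<b.
\end{align*}
Call this step \emph{clear} if $f(x,y')$ and $f(x',y)$ both vanish in
$\C[[U]]$. The formulas show:
\begin{equation}\label{step}
\text{at a clear step, either } \tfrac1a>\tfrac1b,
\text{ or } a=b \text{ and } h^0(x',y')\ne0.
\end{equation}
In the second case we take another step, from $x',y'$, using the other
variable. If all steps up to and including the first with $a\ne b$ are clear,
then the continued fraction of the successive $a$'s is at least that of the
$b$'s.

\sh{Conditions (Y) and (S)}
By symmetry assume $n_i>0$. If $i$ is even, let $U=Y$ and $e=1$, and let $f$ be
whichever of $u,z$ is non-zero at vertex $i$. If $i$ is odd, let $U=S$, $e=2$
and $f=v$. In $\C[[U]]$ we have
\[ U^e=f(i,i)=U^{n_i}h(i,i-1). \]
So $n_i\le e$, which gives the bounds on all letters. Suppose that $n_i=e$.
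Then $h^0(i,i-1)=1$, and we start comparing there. Step $j\ge1$ has
\[ x=i+j-1,\quad y=i-j,\quad a=n_{i+j},\quad b=-n_{i-j}. \]
Since $x-y'=x'-y=2j$, it is clear for $j<p/2$. At $j=p/2$ we have $a=-b$, so
the comparison ends no later than that. We obtain $r_i\ge-l_i$, as required,
unless step $p/2$ is reached and is not clear.

In that event the letters $n_{i+j}$ and $n_{i-j}$, for $0<j<p/2$, cancel in the
winding numbers. As the last step is not clear, $n_{i+p/2}$ is a letter of the
same type as $n_i$. If both are $S$-letters, then $w_u=w_z=0$, contrary to
\eqref{nonzero}. If both are $Y$-letters, they have the same colour, by the
choice of $f$. Then \eqref{nonzero} forces $n_{i+p/2}=1$, so $1/a>1/b$ and
$r_i\ge-l_i$ after all.

\sh{Condition ($\Omega$)}
Proposition~\ref{obstruction} now applies, and we take $f=\omega$. By symmetry
assume that $n_{i-1}=n_i=n_{i+1}=1$, with $i$ odd. This triple contributes $1$
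to each of $w_u$ and $w_z$. If $n_{i-2}$ and $n_{i+2}$ are both negative,
($\Omega$) holds at $i$. Otherwise we may assume $b=n_{i+2}>0$, using both
symmetries together.

There is a special path from $i-2$ to $i+2$. Another path could contribute to
$\omega(i-2,i+2)$ only if $p$ divided $8$ and
$n_{i-3}=n_{i-4}=n_{i-5}=-1$. That would give $p=8$ and $w_u=w_z=0$. Hence
$\omega(i-2,i+2)=S^{b-1}$, and modulo $Y$
\[ S^{b-1}=S^bh(i-2,i+1)+S^{-n_{i-2}}h(i-3,i+2), \]
the last term being present only if $n_{i-2}<0$. As $b\le2$, it follows that
\[ n_{i+2}=2,\qquad n_{i-2}=-1,\qquad h^0(i-3,i+2)=1. \]
In particular $p\ge6$. The same argument shows that every special path has
$b=2$, so all entries of $\omega$ are divisible by $S$.

Start comparing at $h^0(i-3,i+2)$. Step $j\ge1$ has
\[ x=i-2-j,\quad y=i+1+j,\quad a=-n_{i-2-j},\quad b=n_{i+2+j}. \]
The comparison ends no later than $j=p/2-2$, where $a=-b$. Suppose that we
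reach a step $j$ which is not clear. It must use $S$, so $j$ is even. Also
$y'-x=y-x'=2j+4$ must be $\pm4$ modulo $p$, so $2j+8=p$. Put $k=i+p/2$, an odd
number. Modulo $p$, the special path responsible runs from $k+2$ to $k-2$ or
from $k+1$ to $k-3$. Either way $n_{k-1}=n_k=n_{k+1}=-1$. This triple cancels
the triple at $i$ in $w_u$ and $w_z$, and the earlier steps cancel the other
$Y$-letters in pairs. This contradicts \eqref{nonzero}.

So all steps are clear, and $-l_{i-2}\ge r_{i+2}$. Therefore
\[ \phi(r_{i+1})+\phi(l_{i-1})
 =\frac1{3-r_{i+2}}-\frac1{3+l_{i-2}}\le0. \qedhere \]
\end{proof}

\begin{prop}\label{rigid}
Let $X$ be a graded complex over $\cB$ which lifts, and on which $u,v,z$ are
null-homotopic. Then $\sigma X\cong X$, preserving both gradings, for every
diagonal automorphism $\sigma$.
\end{prop}

\begin{proof}
As $X$ is graded, it is preserved up to isomorphism by the automorphism that
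multiplies elements of degree $k$ by $\lambda^k$, for every
$\lambda\in\C^\times$. Only finitely many eigenvalues of monodromy occur in
$\widehat X$. By \eqref{monodromy}, every band of $\widehat X$ is balanced. By
Proposition~\ref{winding}, its winding numbers vanish.

Write $X$ as a sum of indecomposable graded complexes, and let $X'$ be one of
them. By \eqref{monodromy} there is an isomorphism
$f\colon\sigma\widehat{X'}\to\widehat{X'}$. Let $g$ be its inverse. The
homogeneous components of $f$ and $g$ are chain maps, and
$\sum_jg_{-j}f_j=1$, a finite sum. The degree zero endomorphisms of $\sigma X'$
form a local ring, so some $g_{-j}f_j$ is invertible. As $X'$ is
indecomposable, $f_j$ is an isomorphism. The complexes $\sigma X'$ and $X'$ have
the same graded terms, so $j=0$.
\end{proof}

\section{Chain complex of a tangle diagram}\label{tangles}

We use the Khovanov--Rozansky construction over $\C[s,t]$, with potential
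\[ \psi(x)=x^{N+1}+tx^2+sx,\qquad \deg x=2,\quad \deg t=2N-2,\quad \deg s=2N. \]
Each edge of a diagram carries a variable. A crossing is assigned a two-term
complex, formed by the factorizations of its oriented smoothing and of the wide
edge. The complex $C(T)$ of a diagram $T$ is the tensor product of these. We
may assume that every component has a crossing. We need the following facts
from \cite{KR1} and its equivariant versions \cite{Kr,Wu}.

(i) Write $E_i$ for a wide edge joining strands $i$ and $i+1$ of $n$ parallel
strands. Then
\[ E_iE_i\simeq E_i\{1\}\oplus E_i\{-1\},\qquad
 E_iE_{i+1}E_i\oplus E_{i+1}\simeq E_{i+1}E_iE_{i+1}\oplus E_i. \]
Closing the last strand of the identity, or of $E_{n-1}$, gives a sum of
grading shifts of the identity on $n-1$ strands, all with parity reversed.

(ii) The homology of a closed resolution is a finitely generated free
$\C[s,t]$-module, killed by $\psi'(x)$ for each edge variable $x$. Setting
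$s=t=0$ in it gives the homology used in \cite{KR1}.

\sh{Coordinates}
Draw a four-ended tangle with incoming ends $x_1,x_2$ at the bottom and
outgoing ends $x_3,x_4$ at the top, each pair listed from left to right. Its
potential is
\[ W=\psi(x_3)+\psi(x_4)-\psi(x_1)-\psi(x_2)
 \in\Lambda=\C[s,t,x_1,x_2,x_3,x_4]. \]
Put
\begin{align*}
m&=\tfrac14(x_1+x_2+x_3+x_4), & \ell&=x_3+x_4-x_1-x_2,\\
u&=\tfrac12(x_1-x_2-x_3+x_4), & v&=\tfrac12(x_1-x_2+x_3-x_4).
\end{align*}
Modulo $\ell$ we have $u=x_1-x_3$, $v=x_1-x_4$ and $uv=x_3x_4-x_1x_2$. Express
$W$ in $s,t,m,\ell,u,v$. The part not involving $\ell$ is divisible by $uv$, so
\[ W=uvz+\ell\ell',\qquad z\in-2t+\C[m,u,v],\quad \ell'\in s+\C[t,m,\ell,u,v]. \]
Hence $\Lambda=\C[m,u,v,z,\ell,\ell']$. The parameters $s,t$ were introduced to
make $z$ and $\ell'$ independent variables.

The smoothing and the wide edge are Koszul factorizations of $W$ on the regular
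sequences $(u,\ell)$ and $(uv,\ell)$. Such a factorization is determined by the
sequence and the potential, see \cite[Section 3.1]{MV2}. They are therefore
isomorphic to
\[ I'=I\otimes(\ell;\ell'),\qquad B'=B\otimes(\ell;\ell'), \]
with scalars extended to $\Lambda$. The endomorphism complex of $(\ell;\ell')$
over $\C[\ell,\ell']$ has homology $\C$. Thus $\End(I'\oplus B')=\cB[m]$. The
differential of a crossing is non-zero and has degree one, so we may take it
to be $S\otimes1$.

Every tangle with these orientations has a diagram $T$ obtained from a braid
on $n$ strands by closing all but the first two \cite[Section 3]{J}. Fix such a
diagram. The next statement is the equivariant form of a reduction used in
\cite{J}.

\begin{prop}\label{reduce}
Up to a common shift of parity, every resolution of $T$ is homotopy equivalent
over $\Lambda$ to a finite sum of grading shifts of $I'$ and $B'$.
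\end{prop}

\begin{proof}
The degree zero endomorphisms of $I'$ and $B'$ are scalars, so by
Krull--Schmidt such sums are closed under direct summands. A resolution is the
partial closure of a product of $E_i$'s. We induct on $n$ and then on the length
of the product, the parity shift being $n-2$. By (i) and induction, the claim is
unaffected by applying a braid relation to the product. By braid relations, a
non-reduced product can be given a factor $E_iE_i$, and a reduced one can be
made to contain $E_{n-1}$ at most once. In the first case (i) lowers the length,
and in the second it lowers $n$.
\end{proof}

We ignore the parity shift. Replacing each term of $C(T)$ in this way gives a
complex $C$ over $\cB[m]$. Let $\rho$ be one of the three rotations, and $\rho T$
the rotated diagram, with orientation reversed if the mutation is negative.

\begin{prop}\label{diagonal}
Over the homotopy category of factorizations, $C(\rho T)$ is isomorphic to
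$\sigma C$, where $\sigma$ is a diagonal automorphism of $\cB$ extended by
$\sigma(m)=m$.
\end{prop}

\begin{proof}
The permutation $\rho$ of the $x_i$ is $(12)(34)$, $(13)(24)$ or $(14)(23)$.
It multiplies $(u,v,\ell,W)$ by the signs $(-,-,+,+)$, $(-,+,-,-)$ or
$(+,-,-,-)$ respectively, and so fixes $m$, $z$ and $\ell'$. Let $c=1$ in the
first case and $c=\sqrt{-1}$ in the others. Substituting $\rho$ and multiplying
$\partial$ by $c$ defines an autoequivalence $\Phi$ of factorizations of $W$.
Rescaling $\theta$ identifies the images of $I$, $B$ and $(\ell;\ell')$ with
the originals. It takes the images of $S$ and $Y$ to non-zero multiples of $S$
and $Y$. So $\Phi$ induces a diagonal automorphism $\sigma$. It also preserves
the complex of a single crossing up to isomorphism, since that complex has only
one arrow.

Give each edge of $\rho T$ the variable of the corresponding edge of $T$.
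Corresponding crossings have the same sign, and the positions of their four
edges differ by $\rho$. By the last paragraph, the complex of a crossing of
$\rho T$ is that of the crossing of $T$, with $\partial$ multiplied by $c$.
This operation commutes with tensor products. Restoring the standard names of
the four boundary variables, we get $C(\rho T)\cong\Phi C(T)$.
\end{proof}

\section{Invariance under mutation}

\subsection{Rational coefficients}

Write $K(a_1,\dots,a_k)$ for the graded Koszul complex of $a_1,\dots,a_k$,
placed in the homological direction. Let $K=K(m,u,v,z)$.

\begin{prop}\label{local}
The complexes $C\otimes K$ and $\sigma C\otimes K$ over $\cB[m]$ are homotopy
equivalent.
\end{prop}

\begin{proof}
Let $C_0$ be the complex over $\cB$ obtained from $C$ by setting $m=0$, and let
$X=C_0\otimes K(u,v,z)$. Clearly $u,v,z$ are null-homotopic on $X$.

To see that $X$ lifts, consider the functor $\Psi(M)=M/(\ell,m)M$ to
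factorizations of $uvz$ over $R$. The factorization $(0;\ell')$ over
$\C[\ell']$ is homotopy equivalent over $\C$ to one odd copy of $\C$. So, up to
a shift of parity, $\Psi$ takes $I',B'$ to $I,B$, and acts on their morphisms by
setting $m=0$. The differential of $\Psi C(T)\otimes K(u,v,z)$ squares to zero
exactly, and this complex induces $X$. By the example after \eqref{lift}, $X$
lifts. Proposition~\ref{rigid} gives $\sigma X\cong X$.

Both $C\otimes K(m)$ and $C_0[m]\otimes K(m)$ are bounded complexes of
projective $\cB[m]$-modules quasi-isomorphic to $C/mC$. They are therefore
homotopy equivalent, and $C\otimes K\simeq X[m]\otimes K(m)$. It follows that
$\sigma(C\otimes K)\simeq C\otimes K$. Finally
$\sigma(C\otimes K)\cong\sigma C\otimes K$, since $\sigma$ only rescales
$m,u,v,z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By invariance under Reidemeister moves, we may assume that $D_1$ and $D_2$ are
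obtained by gluing $T$ and $\rho T$ to the same outer diagram $T'$, and that
the marked edge carries $x_1$. Let $P_i$ be the complex of $\Lambda$-modules
obtained from $C(D_i)$ by taking the homology of each factorization. Tensoring
with $C(T')$ and taking this homology is an additive $\Lambda$-linear functor.
Propositions \ref{diagonal} and \ref{local} therefore give
\begin{equation}\label{glued}
P_1\otimes K\simeq P_2\otimes K.
\end{equation}

By Propositions \ref{reduce} and \ref{diagonal}, $\ell$ and $\ell'$ act on
$P_i$ by zero. Both $(m,u,v,z)$ and $(x_1,u,v,t)$ are homogeneous coordinate
systems of the polynomial ring $\Lambda/(\ell,\ell')$. Their Koszul complexes
are minimal resolutions of $\C$, hence isomorphic. Thus
\[ P_i\otimes K\cong P_i\otimes K(t,x_1)\otimes K(u,v). \]

At a crossing, the difference of the two variables along either strand acts as
$\pm S^2$. It is null-homotopic through the reverse map $S$, which commutes
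with all the variables. The four ends of $T$ lie on one component of $D_1$, and
the same is true in $D_2$. So $u$ and $v$ are $\Lambda$-linearly null-homotopic
on $P_i$. Tensoring with $K(u,v)$ therefore multiplies the bigraded Poincar\'e
polynomial of $P_i\otimes K(t,x_1)$ by a fixed non-zero polynomial. By
\eqref{glued}, the two complexes $P_i\otimes K(t,x_1)$ have the same Poincar\'e
polynomial.

By (ii), each term of $P_i$ is a graded module over
$\C[s,t,x_1]/(\psi'(x_1))=\C[t,x_1]$ which is finite and free over $\C[s,t]$.
It is thus maximal Cohen--Macaulay, hence free, over $\C[t,x_1]$. So
$P_i\otimes K(t,x_1)$ is quasi-isomorphic to
\[ P_i/(t,x_1)P_i=P_i/(s,t,x_1)P_i. \]
This is $\overline C_N(D_i)\otimes\C$, up to a fixed shift. Complexes of graded
vector spaces with isomorphic homology are homotopy equivalent, and the theorem
follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{homfly}]
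The reduced HOMFLY-PT homology $\overline H^{i,j,k}$ of a knot is
finite-dimensional. Rasmussen \cite[Theorem 1]{Ra} proves that, for all large
$N$, the reduced $\mf{sl}(N)$ homology in bidegree $(a,b)$ is the sum of the
$\overline H^{i,j,k}$ with $i+Nj=a$ and $(k-j)/2=b$. Given two mutant knots,
take $N$ so large that this holds for both, and that distinct tridegrees
occurring for either knot have distinct bidegrees. Now apply
Theorem~\ref{main}.
\end{proof}

\subsection{Coefficients modulo 2}\label{modtwo}

We return to webs and foams to prove Theorem~\ref{two}. We use the deformation
of $\cF$ from \cite{MV1}, over $\F_2[s,t]$, in which a dot satisfies
$X^3=tX+s$. Setting $s=t=0$ recovers $\cF(D)\otimes\F_2$. The circle, digon and
square decompositions of \cite{Kh} hold locally in this theory. The elementary
symmetric functions of the dots on three facets along a singular arc are
$0,t,s$. Modulo 2, the evaluation of a foam does not depend on orientations.
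In particular, reversing the orientation of a link does not change its complex.

\sh{Reduction to one rotation}
The arcs of the inner tangle pair up the four points, and so do the arcs of the
outer tangle. The two pairings are different, since the points lie on one
component. They give two of the three rotations, and the third is their
product. Mutating the inner tangle is the same as mutating the outer one, up to
reversing the orientation of the link. So it is enough to treat the rotation
of a tangle $T$ that exchanges the two ends of each of its arcs. Draw $T$ with
ends numbered as in Section~\ref{tangles}, and with arcs joining $1$ to $4$ and
$2$ to $3$. The mutation $\rho$ is then a half-turn of the plane, followed by
reversal of orientations.

\sh{The foam algebra}
Only two webs with this boundary have no circles, digons or squares \cite{Ku}.
They are the two flattenings $I$ and $B$ of a crossing. Let $S$ denote the
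basic foams between them, and $x_i$ a dot next to the $i$-th end. Put
\[ u=x_1+x_3,\qquad v=x_1+x_4,\qquad z=x_1^2+x_1x_2+x_2^2+t. \]
Morphisms between two webs form the homology of the closed web obtained by
gluing them. For $I$ and $B$ the closed webs are two circles, the theta web, and
the theta web with a digon added. The circle and digon decompositions give
\[ \End(I)=\F_2[x_1,v,z]/(vz),\qquad \End(B)=\F_2[x_1,u,v]/(uv), \]
and show that $\Hom(I,B)$ and $\Hom(B,I)$ are free over $\F_2[x_1,v]$ on $S$.
Here $u$ vanishes on $I$ and $z$ vanishes on $B$. The disc removal relation
gives $S^2=v$ on $I$. On $B$, the element $S^2$ is linear in $x_1,u,v$, is
killed by $u$, and satisfies $S^2\cdot S=vS$. So it equals $v$ too. Thus
$\End(I\oplus B)=\cB[x_1]$, where the path algebra $\cB$ is now taken over
$\F_2$.

The complex of $T$ is homotopy equivalent to a complex $(C,d)$ over $\cB[x_1]$
in which all entries of $d$ have positive degree. The automorphism $\rho$ fixes
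$\cB$ and sends $x_1$ to $x_4=x_1+v$. The complex of $\rho T$ is homotopy
equivalent to $(C,\rho(d))$.

\sh{The isomorphism}
We argue as in \cite{We2,J}. Define a $\cB$-linear operator $\nabla$ by
$\nabla(x_1^k)=((x_1+v)^k+x_1^k)/v$, the division taking place in
$\F_2[x_1,v]$. Then
\[ \rho=1+v\nabla,\qquad \nabla(fg)=\nabla(f)g+\rho(f)\nabla(g). \]
Applying $\nabla$ to $d^2=0$ gives $\rho(d)\nabla(d)=\nabla(d)d$. The ends $1$
and $4$ lie on one arc, and dots slide through crossings up to homotopy because
$S^2=v$. Hence $v=dh+hd$ for some $h$. The map $f=1+\nabla(d)h$ preserves both
gradings, and
\[ \rho(d)f+fd=v\nabla(d)+\nabla(d)(dh+hd)=0. \]
So $f$ is a chain map from $(C,d)$ to $(C,\rho(d))$.

Modulo $S$ and $Y$, write $d=x_1d'+O(x_1^2)$ and $h=h'+O(x_1)$. The equations
$d^2=0$ and $dh+hd=v$ give $d'^2=0$ and $d'h'=h'd'$. Modulo elements of positive
degree, $f$ is $1+d'h'$, and $(d'h')^2=0$. Therefore $f$ is invertible. Gluing
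on the outer tangle and setting $s=t=0$ proves Theorem~\ref{two}. \qed

\end{document}
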